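\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\usepackage{hyperref}

\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[A Tits alternative on the sphere]{On the Tits alternative for area-preserving homeomorphisms of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated group of area-preserving homeomorphisms of the $2$-sphere either contains a nonabelian free group or is residually finite. More generally, any group of such homeomorphisms without nonabelian free subgroups is residually virtually solvable, and the word ``residually'' cannot be removed. In particular, Thompson's group $F$ has no faithful area-preserving action on the sphere.
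\end{abstract}

\maketitle

\section{Introduction}

Tits~\cite{Tits} proved that a linear group in characteristic zero either contains a nonabelian free group or is virtually solvable. It is a long-standing problem to find what remains of this alternative for groups of transformations of a compact manifold; see Fisher~\cite{Fisher} for a survey of the analogy with linear groups. On the circle the literal statement fails, since Thompson's group $F$ has no nonabelian free subgroup, by Brin--Squier~\cite{BS}. The substitute, conjectured by Ghys and proved by Margulis~\cite{Margulis}, is that a group of circle homeomorphisms without such subgroups preserves a probability measure.

For groups of area-preserving maps of a surface a conclusion of this kind is empty, and one looks for an algebraic one. Franks--Handel~\cite{FH13} conjectured the classical alternative for real analytic maps. They proved it in genus zero for groups containing an element of infinite order with zero entropy and at least three periodic points. Other results concern special classes of smooth groups, such as nilpotent groups~\cite{FH03} and groups of bounded exponent~\cite{HKR}. Wang~\cite{Wang} has extended part of the smooth theory to homeomorphisms of aspherical surfaces. To our knowledge, no alternative valid for all finitely generated groups of area-preserving maps of the sphere has been established, even for real analytic maps.

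In this paper we prove one with no regularity assumption. First we obtain an alternative for isometry groups of Hermitian forms with finitely many negative squares (Theorem~\ref{thm:pontryagin}). Next we attach such forms to an atomless measure on the sphere and let the measure-preserving homeomorphisms act on them (Theorem~\ref{thm:action}). This gives the main result (Theorem~\ref{thm:main}): a group of area-preserving homeomorphisms without nonabelian free subgroups is residually virtually solvable, and it is residually finite if it is finitely generated. The theorem applies to arbitrary invariant measures, so it also gives a fixed point theorem for amenable groups (Corollary~\ref{cor:amenable}). We end by showing that the classical alternative fails for homeomorphisms (Theorem~\ref{thm:growth}). The conjecture of Franks--Handel in the analytic category is not settled here.

Finally, we indicate where the ingredients come from. Our form is a version, for a diffuse measure, of the invariant form of the Burau and Gassner representations, studied by Squier~\cite{Squier}, Deligne--Mostow~\cite{DM} and Thurston~\cite{Thurston}. Gambaudo--Ghys~\cite{GG04,GG05} related the Burau form to signatures of braids, and applied such signatures to area-preserving diffeomorphisms. A similar pairing of Lagrangians, weighted by area, appears in Biran--Cornea--Zhang~\cite{BCZ}. The proof of Theorem~\ref{thm:pontryagin} combines the ping-pong of Tits with limit operators of minimal rank, as in Goldsheid--Margulis~\cite{GM}; for amenable groups, compare Duchesne~\cite{Duchesne}. Cantat~\cite{Cantat} used an infinite dimensional indefinite form to obtain the Tits alternative for the Cremona group.

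\section{Preliminaries}

From now on, a \emph{free subgroup} means a nonabelian one. The absence of free subgroups passes to quotients and to extensions with abelian kernel. A subgroup of $\GL_n(\C)$ without free subgroups is virtually solvable~\cite{Tits}, and a finitely generated subgroup of $\GL_n(\C)$ is residually finite~\cite{Malcev}.

We recall some facts on indefinite forms, for which we refer to~\cite[Chapter IX]{Bognar}. A Hermitian form $h$ on a complex vector space $V$ has $\kappa$ \emph{negative squares} if $\kappa$ is the largest dimension of a negative definite subspace. Suppose that $\kappa<\infty$, and let $N$ be such a subspace, with a basis satisfying $h(v_i,v_j)=-\delta_{ij}$. Then
\begin{equation}\label{eq:norm}
\norm{x}^2=h(x,x)+2\sum_{i=1}^{\kappa}|h(x,v_i)|^2
\end{equation}
defines a Hilbert seminorm with $|h(x,y)|\le\norm{x}\norm{y}$. Hence different choices of $N$ give equivalent seminorms. The separated completion of $V$ is called a \emph{Pontryagin space}. Unless stated otherwise, orthogonality refers to $h$, and an \emph{isometry} is a linear bijection preserving $h$. Isometries are bounded.

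In a Pontryagin space, $h$ is nondegenerate and $N^\perp$ is positive definite. It follows that a subspace on which $h\le 0$ has dimension at most $\kappa$. Any subspace $M$ has its own completion, and the canonical map from $M$ to it is bounded. If two families $(x_i)$ and $(y_i)$ span dense subspaces and $h(x_i,x_j)=h(y_i,y_j)$ for all $i,j$, then there is an isometry sending $x_i$ to $y_i$. Indeed, the map is well defined on the span by nondegeneracy, and it matches the norms \eqref{eq:norm} given by a subspace $N$ of that span and by its image. We also use the following theorem of Ostrovskii--Shulman--Turowska~\cite{OST}: a norm bounded group of isometries of a Pontryagin space leaves invariant a negative definite subspace of dimension $\kappa$.

From plane topology we need the Schoenflies theorem and the tameness of graphs~\cite[Sections 9 and 10]{Moise}. The latter says that a finite graph embedded in the plane can be made polygonal by a homeomorphism which is arbitrarily close to the identity and is supported in a given neighbourhood of the graph. We also note that an atomless finite measure on the plane gives positive mass to at most countably many lines. Likewise, any arc can be replaced by a nearby arc of measure zero with the same endpoints, since it has uncountably many parallel copies meeting only at the endpoints.

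\section{Isometry groups of Pontryagin spaces}

Let $\Pi$ be a separable Pontryagin space with $\kappa$ negative squares, with the Hilbert norm given by some $N$. We write $T^\dagger$ for the adjoint of an operator $T$ with respect to $h$. Given a group $G$ of isometries, let $\mathcal S$ be the set of weak operator limits of bounded sequences $c_ng_n$, where $g_n\in G$ and $c_n>0$ tends to $0$.

\begin{lem}\label{lem:limits}
The set $\mathcal S$ is stable under products, under $\dagger$, and under left and right multiplication by $G$. It contains a nonzero operator if $G$ is unbounded. If $T=\lim c_ng_n\in\mathcal S$, then $h\le0$ on the range of $T$, so that $T$ has finite rank $r$. Moreover, the norm distance from $c_ng_n$ to the operators of rank at most $r$ tends to $0$.
\end{lem}

\begin{proof}
On bounded sets the weak operator topology is compact and metrizable, the adjoint is continuous, and the product is separately continuous. Since $g^\dagger=g^{-1}$, this gives the first assertion. The function $y\mapsto h(y,y)$ is weakly lower semicontinuous by \eqref{eq:norm}. Hence $h(Tx,Tx)\le\liminf c_n^2h(x,x)=0$.

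Let $P$ be the orthogonal projection onto $N$. By \eqref{eq:norm}, an isometry $g$ satisfies $\norm{gx}\le\norm{x}+\sqrt2\norm{Pgx}$. The same holds for its Hilbert adjoint $g^*$, which is again an isometry. By the min-max principle, the singular values satisfy
\[
s_j(g)\le1+\sqrt2\,s_j(Pg)=1+\sqrt2\,s_j(g^*P)\le3+2s_j(PgP).
\]
Now $c_nPg_nP$ converges in norm to $PTP$, which has rank at most $r$. Therefore $c_ns_{r+1}(g_n)\to0$. If $\norm{g_n}\to\infty$, the case $j=1$ shows that every weak limit point of $g_n/\norm{g_n}$ is nonzero.
\end{proof}

\begin{thm}\label{thm:pontryagin}
Let $G$ be a group of isometries of a separable Pontryagin space $\Pi$. If $G$ has no free subgroup, then there is a closed $G$-invariant subspace $W\subset\Pi$ of finite codimension on which $h\ge0$.
\end{thm}

\begin{proof}
We argue by induction on $\kappa$, the case $\kappa=0$ being trivial. Suppose that some finite dimensional invariant subspace $M$ contains a vector $x\neq0$ with $h(x,x)\le0$. Then $M^\perp$ is closed, invariant and of finite codimension. It has fewer than $\kappa$ negative squares, since otherwise $x$ would lie in a positive definite subspace. We apply the induction hypothesis to the completion of $M^\perp$ and take the preimage in $M^\perp$ of the resulting subspace.

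Assume now that there is no such $M$. We will find a free subgroup. By the theorem of~\cite{OST}, the group $G$ is unbounded. Let $T$ be a nonzero element of $\mathcal S$ of minimal rank $r$, and let $E$ and $E'$ be the ranges of $T$ and $T^\dagger$. The kernel of $T$ is $E'^\perp$. If $TgT^\dagger=0$ for all $g\in G$, then $h$ vanishes on the span of $GE'$. This span is then finite dimensional, contrary to our assumption. So some $T_0=TgT^\dagger$ is nonzero. By minimality, both $T_0$ and $T_0^\dagger$ have range $E$.

The span of $GE$ is infinite dimensional. Thus there is a sequence of translates of $E$, none of which lies in the span of the preceding ones. No infinite subsequence is pairwise orthogonal, since we would have $h\le0$ on its span. By Ramsey's theorem there are four translates $E_i=f_iE$, with $f_i\in G$, no two of which are orthogonal. Put
\[
T_{i,1}=f_iT_0f_i^{-1},\qquad T_{i,-1}=T_{i,1}^\dagger\qquad(1\le i\le4).
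\]
These operators have range $E_i$ and kernel $E_i^\perp$. We call two indices $s=(i,\pm1)$ and $t=(j,\pm1)$ \emph{adjacent} if $i\ne j$. In that case $T_sT_t$ is a nonzero element of $\mathcal S$, so it has rank $r$. Passing to the $r$-th exterior power, we find $\delta>0$ such that $\norm{\Lambda^rT_s\,\Lambda^rT_t}>2\delta$ for all adjacent $s,t$.

Write $T_{i,1}=\lim_nc_{i,n}g_{i,n}$. We choose integers $n_1,\dots,n_4$ and put
\[
g_i=g_{i,n_i},\qquad c_i=c_{i,n_i},\qquad A_{i,\pm1}=\Lambda^r(c_ig_i^{\pm1}).
\]
As $n_i\to\infty$, the operator $A_{i,\pm1}$ stays bounded and converges weakly to $\Lambda^rT_{i,\pm1}$. The norm is weakly lower semicontinuous. So, choosing $n_1,n_2,n_3,n_4$ large one after another, we can ensure that $\norm{A_sA_t}>2\delta$ for all adjacent $s,t$. Given $\epsilon>0$, Lemma~\ref{lem:limits} lets us also ensure that $c_i^r<\epsilon$ and that $A_s$ is within $\epsilon$ of a rank one operator $x\mapsto\langle x,v_s\rangle u_s$. Here $\langle\cdot,\cdot\rangle$ is the Hilbert inner product, $\norm{u_s}=1$, and $\norm{v_s}\le R$ for a constant $R$ independent of $\epsilon\le 1$. For small $\epsilon$ we get
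\[
|\langle u_t,v_s\rangle|\ge2\eta\quad\text{for adjacent }s,t,\qquad\text{where }\eta=\delta/(2R).
\]
In particular, $\eta/R\le1/2$.

Let $B_t$ be the closed ball of radius $\eta/R$ around $u_t$. If $s,t$ are adjacent and $x\in B_t$, then $\lambda=\langle x,v_s\rangle$ satisfies $|\lambda|\ge\eta$ and $\norm{A_sx-\lambda u_s}\le2\epsilon$. For $\epsilon\le\eta^2/(2R)$ this gives $A_sx\in\lambda B_s$. By iteration,
\[
\norm{A_{s_1}\cdots A_{s_\ell}}\ge\eta^\ell/2
\]
whenever consecutive indices are adjacent.

A nontrivial reduced word $w$ in $g_1g_2$ and $g_3g_4$ expands to a word of length $\ell\ge2$ in the $g_i^{\pm1}$ whose consecutive indices are adjacent. Taking also $\epsilon\le\eta/2$, we obtain $\norm{\Lambda^rw}\ge2^{\ell}/2>1$. Hence $w\neq1$, and $g_1g_2$ and $g_3g_4$ generate a free subgroup.
\end{proof}

\section{The Hermitian form of a measure}\label{sec:form}

We view the sphere as the one-point compactification $Q\cup\{\infty\}$ of the open square $Q=(0,1)^2$. Throughout this section $m$ is a positive integer, and $\mu$ is a Borel measure on $Q$ of total mass $2\pi m$ which gives no mass to any vertical line. In particular $\mu$ has no atoms. A set is \emph{null} if it has $\mu$-measure zero. A finite graph in $[0,1]\times(0,1)$ is \emph{admissible} if it is null, polygonal, and has no vertical edge.

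For an oriented admissible segment $e$, let $\Phi(e)$ be the mass of the region vertically below $e$, with the sign $+$ if $e$ runs to the right and $-$ otherwise. We extend $\Phi$ additively to paths. If $c$ is an admissible simple closed curve in $Q$, and $D$ is the component of $S^2\setminus c$ on its right, then
\begin{equation}\label{eq:holonomy}
e^{i\Phi(c)}=e^{i\mu(D)}.
\end{equation}
This holds even when $\infty\in D$, because the total mass belongs to $2\pi\Z$.

A \emph{flow} $z$ on an admissible graph assigns to each oriented edge a complex function along that edge, subject to three rules.
\begin{enumerate}
\item Reversing the orientation changes the sign of the function.
\item For points $p,q$ on an edge one has $z(q)=e^{i\Phi([p,q])}z(p)$.
\item At every vertex in $Q$, the values on the outgoing edges add up to $0$.
\end{enumerate}
We identify flows under subdivision and under the addition of edges carrying the value $0$. They then form a vector space $V$.

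Let $z,z'$ be flows on a common graph. At a vertex $v\in Q$, list their outgoing values counterclockwise as $z_1,\dots,z_k$ and $z'_1,\dots,z'_k$. We also count the left side of the square as a single vertex, with its edges listed from bottom to top, and the right side as another, with its edges listed from top to bottom. Define
\begin{equation}\label{eq:form}
h(z,z')=\frac1{2i}\sum_v\sum_{j,l}\sign(j-l)\,z_j\overline{z'_l}.
\end{equation}
By rule (3), the term of a vertex in $Q$ is unchanged when the first edge is moved to the end of the list, and it vanishes at a vertex of valence two. Thus $h$ is a well defined Hermitian form on $V$.

\begin{lem}\label{lem:index}
The form $h$ has at most $m$ negative squares, and the completion $\widehat\Pi$ of $V$ is separable.
\end{lem}

\begin{proof}
Put $t(x)=\mu((0,x)\times(0,1))$. This is a continuous nondecreasing function from $[0,1]$ onto $[0,2\pi m]$. Disintegrate $\mu=\int\mu_x\,dt(x)$, where $\mu_x$ is a probability measure on the vertical line over $x$.

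Fix a flow $z$. On a vertical line containing no vertex, let $y_j(x)$ be the heights of the edges, and let $c_j(x)$ be the values of $z$ for the rightward orientation. Put $w_j(x)=\mu_x((0,y_j(x)))$. Rule (2) says that $dc_j=iw_jc_j\,dt$. Define
\begin{gather*}
F(x)=\sum_jc_j,\qquad f(x,y)=\sum_{j:\,y_j>y}c_j,\qquad u(x)=\int f\,d\mu_x=\sum_jw_jc_j,\\
S(x)=\sum_{j,l}\sign(y_j-y_l)\,c_j\overline{c_l}.
\end{gather*}
By rule (3) the function $F$ extends continuously across the vertices, and $dF=iu\,dt$. Between vertices we have
\[
dS=i\sum_{j,l}|w_j-w_l|\,c_j\overline{c_l}\,dt.
\]

We claim that a vertex $v\in Q$ contributes a jump to $S$ equal to its inner sum in \eqref{eq:form}, with $z'=z$. Only pairs of edges at $v$ contribute to the jump, by rule (3). List the edges to the right of $v$ from bottom to top, and then those to the left from top to bottom. The pairs lying on the same side give the jump, and the remaining pairs cancel by rule (3). This proves the claim. The inner sums for the two sides of the square are $S(0+)$ and $-S(1-)$. Consequently
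\[
h(z,z)=-\frac12\int\sum_{j,l}|w_j-w_l|\,c_j\overline{c_l}\,dt.
\]
On the other hand,
\[
\int|f|^2\,d\mu_x=\sum_{j,l}\min(w_j,w_l)\,c_j\overline{c_l}
=\re(u\overline F)-\frac12\sum_{j,l}|w_j-w_l|\,c_j\overline{c_l}.
\]
Combining these identities and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:energy}
h(z,z)=\int|f|^2\,d\mu-\int\re(u\overline F)\,dt\ \ge\ \int\bigl(|u|^2-\re(u\overline F)\bigr)\,dt.
\end{equation}

We may regard $U=e^{-it/2}F$ as a Lipschitz function of $t\in[0,2\pi m]$. Its derivative is $ie^{-it/2}(u-F/2)$. Hence the right hand side of \eqref{eq:energy} equals
\[
\int_0^{2\pi m}\Bigl(|U'(t)|^2-\frac14|U(t)|^2\Bigr)\,dt.
\]
Expand $U$ in the functions $\cos(kt/2m)$, $k\ge0$. The integral is nonnegative as soon as the coefficients with $k<m$ vanish. These are $m$ linear conditions on $z$, which proves the first assertion.

The equality in \eqref{eq:energy} also shows that $h$ is bounded with respect to the norm of $(f,F)$ in the separable space $L^2(\mu)\oplus L^2(dt)$. This gives the second assertion.
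\end{proof}

A \emph{crosscut} is an arc $\gamma$ in $[0,1]\times(0,1)$ from the left side to the right side, meeting these sides only at its endpoints. It divides $Q$ into two parts, and we let $a(\gamma)$ be the mass of the lower one. If $\gamma$ is admissible, then $a(\gamma)=\Phi(\gamma)$, and $\gamma$ carries a unique flow $[\gamma]$ with initial value $1$. For admissible crosscuts which are disjoint or equal, \eqref{eq:form} gives
\begin{equation}\label{eq:nested}
h([\gamma],[\gamma'])=-e^{i(a(\gamma)-a(\gamma'))/2}\sin\frac{|a(\gamma)-a(\gamma')|}{2}.
\end{equation}
We write $\gamma_n\to\gamma$ if every neighbourhood of $\gamma$ contains $\gamma_n$ for all large $n$.

\begin{lem}\label{lem:crosscut}
The map $\gamma\mapsto[\gamma]\in\widehat\Pi$ extends to all null crosscuts, in such a way that $\gamma_n\to\gamma$ implies $[\gamma_n]\to[\gamma]$ and $a(\gamma_n)\to a(\gamma)$.
\end{lem}

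\begin{proof}
Consider the matrix $M_{jl}=-\sin(|j-l|\pi/2)$, where $0\le j,l<2m$. We have $M_{j,l-1}+M_{j,l+1}=-2\delta_{jl}$ for $0<l<2m-1$. So a vector in the kernel of $M$ is supported on $\{0,2m-1\}$, and it vanishes because $M_{0,2m-1}=\pm1$. Conjugation by the diagonal matrix with entries $(-1)^j$ turns $M$ into $-M$. Thus $M$ has $m$ negative eigenvalues. By \eqref{eq:nested}, there is $\delta>0$ with the following property. If $\beta_0,\dots,\beta_{2m-1}$ are disjoint admissible crosscuts with
\begin{equation}\label{eq:reference}
|a(\beta_j)-(j+\tfrac12)\pi|<2\delta,
\end{equation}
then the span of the $[\beta_j]$ contains a negative definite subspace of dimension $m$.

Let $\gamma$ be a null crosscut. By the Schoenflies theorem and polygonal approximation, there are admissible crosscuts strictly below and strictly above $\gamma$ which enclose an arbitrarily thin strip around it. The mass of such a strip is arbitrarily small, which already gives the assertion on $a$. Fix a closed strip $B$ of this kind with $\mu(B)<\delta$.

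We can find crosscuts $\beta_j$ as in \eqref{eq:reference} which avoid $B$. To see this, identify the part of the square below $B$ with a square by a piecewise linear homeomorphism respecting the four sides. Consider the parallel segments of a small generic slope which join its left and right sides. They correspond to disjoint admissible crosscuts. The value of $a$ varies continuously along this family, and the two triangles left uncovered have arbitrarily small mass. The same applies above $B$.

By Lemma~\ref{lem:index}, we may define the norm \eqref{eq:norm} using a subspace $N$ of the span of the $[\beta_j]$. Let $\alpha,\alpha'\subset B$ be disjoint admissible crosscuts. By \eqref{eq:nested}, the number $\norm{[\alpha]-[\alpha']}$ is a fixed continuous function of $(a(\alpha),a(\alpha'))$, which vanishes on the diagonal.

Now take a strip $B'\subset B$ around $\gamma$ of very small mass, and let $\alpha$ be its lower edge. For every admissible crosscut $\alpha'$ lying strictly between the edges of $B'$, the vector $[\alpha']$ is close to $[\alpha]$. Hence $[\gamma_n]$ is a Cauchy sequence whenever $\gamma_n\to\gamma$ with $\gamma_n$ admissible. We define $[\gamma]$ as its limit. The estimate passes to all null crosscuts strictly between the edges of $B'$, which proves the continuity.
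\end{proof}

\subsection{The action of homeomorphisms}

A homeomorphism of the sphere need not fix $\infty$, so it does not act on crosscuts. We therefore pass to flows which do not reach the sides of the square.

A \emph{theta graph} is a union $Y$ of three arcs, numbered by $\Z/3$, which run from a point $p$ to a point $q$ and are otherwise disjoint. Suppose that $Y\subset Q$ is admissible, and let $\Phi_j$ be the value of $\Phi$ on its $j$-th arc. There is a flow $z_Y$ on $Y$ whose outgoing values at $p$ are
\begin{equation}\label{eq:theta}
e^{i\Phi_{j+1}}-e^{i\Phi_{j+2}}\qquad(j\in\Z/3).
\end{equation}
Indeed, these numbers add up to $0$, and they still do after multiplication by $e^{i\Phi_j}$. We put $C(Y)=\{\lambda z_Y:|\lambda|=1\}$. Convergence of such sets is meant in the Hausdorff distance.

\begin{lem}\label{lem:theta}
The definition of $C(Y)\subset\widehat\Pi$, as the set of unimodular multiples of a vector, extends to all null theta graphs $Y\subset Q$ with the following properties.
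\begin{enumerate}
\item If $k_n$ are homeomorphisms of $S^2$ converging uniformly to the identity and the graphs $k_nY$ are null, then $C(k_nY)\to C(Y)$.
\item If $Y$ and $Y'$ are disjoint, then $C(Y)$ and $C(Y')$ are orthogonal.
\end{enumerate}
\end{lem}

\begin{proof}
Choose disjoint null arcs joining the left side to $p$, and $q$ to the right side, whose interiors lie in $Q\setminus Y$. We call them tails. Together with the arcs of $Y$ they form three null crosscuts $\gamma_j$. Put
\begin{equation}\label{eq:tails}
z=\sum_{j\in\Z/3}\bigl(e^{ia(\gamma_{j+1})}-e^{ia(\gamma_{j+2})}\bigr)[\gamma_j].
\end{equation}
If $Y$ and the tails are admissible, this flow vanishes on both tails and is a unimodular multiple of $z_Y$.

Let $k_n$ be as in (1). We construct tails for $k_nY$. Cut a tail $\tau$ of $Y$ at an interior point $b$ into a piece $\tau'$ meeting the side of the square and a piece $\tau''$ meeting $Y$. Consider the path made of $\tau'$, the segment from $b$ to $k_n(b)$, and $k_n\tau''$. For large $n$ it lies in any given neighbourhood of $\tau$, and it meets $k_nY$ only at its end. We replace it by a nearby null arc with the same properties, which we take admissible if $k_nY$ is admissible. The resulting crosscuts converge to the $\gamma_j$. By Lemma~\ref{lem:crosscut}, the vectors \eqref{eq:tails} for $k_nY$ converge to $z$.

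By the tameness of graphs, followed by a small generic displacement of the vertices, we can choose $k_n$ so that the $k_nY$ are admissible. Then $C(k_nY)$ converges to the set of unimodular multiples of $z$. This set is therefore independent of the tails, and we take it as $C(Y)$. The preceding paragraph now proves (1). Assertion (2) is clear from \eqref{eq:form} for admissible graphs, and follows from (1) in general.
\end{proof}

Let $\Pi$ be the completion of the span of all the sets $C(Y)$ with respect to the restriction of $h$. It is a separable Pontryagin space. We keep the notation $C(Y)$ for the images in $\Pi$, and Lemma~\ref{lem:theta} remains true there. The admissible approximations used above can be chosen to avoid any given finite set. Hence the admissible theta graphs avoiding that set already span a dense subspace of $\Pi$.

\begin{thm}\label{thm:action}
Let $\Gamma$ be a group acting on $S^2$ by homeomorphisms which preserve $\mu$ and the orientation. Let $\widetilde\Gamma$ be the set of pairs $(g,T)$, where $g\in\Gamma$ and $T$ is an isometry of $\Pi$ such that
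\begin{equation}\label{eq:equivariance}
T\,C(Y)=C(gY)\quad\text{for all null theta graphs with }Y\subset Q\text{ and }gY\subset Q.
\end{equation}
Then $\widetilde\Gamma$ is a group, and the projection $\widetilde\Gamma\to\Gamma$ is surjective. Its kernel is abelian and preserves the span of each $C(Y)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:theta}(1), applied to $k_n$ and to $gk_ng^{-1}$, it is enough to check \eqref{eq:equivariance} for admissible graphs avoiding a given finite set. It follows that $\widetilde\Gamma$ is a group. An element of the kernel multiplies each vector of each $C(Y)$ by a scalar. These vectors span a dense subspace, so the kernel is abelian.

It remains to construct $T$ for a given $g\in\Gamma$. Let $\mathcal Y$ be the set of admissible theta graphs in $Q$ avoiding $g^{-1}(\infty)$, and take $Y_1,\dots,Y_k\in\mathcal Y$. They lie in a connected admissible graph $X\subset Q$ avoiding $g^{-1}(\infty)$. Choose homeomorphisms $k_n$ converging to the identity such that $g_nX$ is admissible, where $g_n=k_ng$.

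For large $n$, the map $g_n$ preserves the cyclic order of the edges at every vertex of $X$. If $D$ is bounded by a simple closed curve in $X$, then $\partial(gD)$ is null, and so
\[
\mu(g_nD)\to\mu(gD)=\mu(D).
\]
By \eqref{eq:holonomy}, we have $e^{i\Phi(g_nc)}\to e^{i\Phi(c)}$ for every closed path $c$ in $X$.

Fix a rooted spanning tree of $X$. At each vertex, divide the values of all flows by $e^{i\Phi}$ of the path in the tree from the root to that vertex. Do the same on $g_nX$ with the image of the tree. This does not affect \eqref{eq:form}. In this normalization, the factor by which a flow is multiplied along an edge of $g_nX$ converges to the corresponding factor for $X$. By \eqref{eq:theta}, we can therefore choose $z_{j,n}\in C(g_nY_j)$ whose values at the vertices converge to those of $z_{Y_j}$. Since vertices of valence two do not contribute to \eqref{eq:form}, we get
\[
h(z_{j,n},z_{l,n})\to h(z_{Y_j},z_{Y_l}).
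\]
By Lemma~\ref{lem:theta}(1), along a subsequence each $z_{j,n}$ converges to some $w_j\in C(gY_j)$. Then $h(w_j,w_l)=h(z_{Y_j},z_{Y_l})$.

The sets $C(gY)$ are compact. By Tychonoff's theorem we can choose $w_Y\in C(gY)$ for all $Y\in\mathcal Y$ at once, so that $h(w_Y,w_{Y'})=h(z_Y,z_{Y'})$. The vectors $z_Y$ span a dense subspace. So do the vectors $w_Y$. Indeed, if $Y'\subset Q$ is admissible and avoids $g(\infty)$, then approximating $g^{-1}Y'$ by elements of $\mathcal Y$ shows that $C(Y')$ is a limit of sets $C(gY)$. Hence there is an isometry $T$ with $Tz_Y=w_Y$, and it satisfies \eqref{eq:equivariance}.
\end{proof}

\section{Groups without free subgroups}

We now let the total mass grow. Any neighbourhood of a point of the support then carries a negative vector, and this vector detects the homeomorphisms which move the point.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a group without free subgroups, acting on $S^2$ by homeomorphisms which preserve a Borel probability measure $\nu$. If $g\in\Gamma$ moves a point of $\supp\nu$, then there is a homomorphism $\rho\colon\Gamma\to\GL_n(\C)$, for some $n$, with virtually solvable image and $\rho(g)\neq1$.

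In particular, a group of area-preserving homeomorphisms of $S^2$ either has a free subgroup or is residually virtually solvable. In the second case it is residually finite if it is finitely generated.
\end{thm}

\begin{proof}
By the theorem of Tits, it suffices to find a finite dimensional representation which does not kill $g$. The second paragraph of the statement then follows, using Malcev's theorem.

If $g$ reverses the orientation, we use the orientation character. Otherwise we may replace $\Gamma$ by its orientation-preserving subgroup, since a representation of that subgroup can be induced to $\Gamma$. If $g$ moves an atom of $\nu$, we use the permutation representation on the orbit of that atom, which is finite. If not, $g$ fixes the closure of the set of atoms, so it moves a point in the support of the atomless part of $\nu$. That part is invariant, and we may assume that $\nu$ has no atoms.

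Let $x\in\supp\nu$ satisfy $gx\ne x$, and choose a point $\infty\notin\{x,gx\}$. Identify its complement with $\R^2$. After a rotation, no vertical line has positive mass. Applying a homeomorphism $\R\to(0,1)$ in each coordinate, we are in the setting of Section~\ref{sec:form} for each of the measures $\mu=2\pi m\nu$.

Choose a small closed convex quadrilateral $K\subset Q$ containing $x$ in its interior, with $gK\subset Q\setminus K$. We take one diagonal to be vertical. We also require that the other two vertices, $p$ on the left and $q$ on the right, lie on no line of positive mass. Since $\nu(K)>0$, we can fix $m$ with $\mu(K)>3\pi$.

The broken lines from $p$ to $q$ with one corner on the vertical diagonal are admissible, and the mass below them varies continuously. So three of them, numbered from bottom to top, form a theta graph $Y\subset K$ with
\[
\Phi_2-\Phi_1=\Phi_3-\Phi_2=3\pi/2.
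\]
By \eqref{eq:theta}, the outgoing values of $z=z_Y$ at each of $p$ and $q$, listed counterclockwise, are a unimodular multiple of $(1+i,\,-2i,\,-1+i)$. Each of the two vertices contributes $-2$ to \eqref{eq:form}, so $h(z,z)=-4$.

Let $\widetilde\Gamma$ be the group of Theorem~\ref{thm:action}, let $A$ be the kernel of $\widetilde\Gamma\to\Gamma$, and choose $(g,T)\in\widetilde\Gamma$. The graphs $Y$ and $gY$ are disjoint, so $Tz$ is orthogonal to $z$ by Lemma~\ref{lem:theta}(2). Therefore
\begin{equation}\label{eq:negative}
h(Tz-\lambda z,\,Tz-\lambda z)=-4(1+|\lambda|^2)<0\qquad\text{for all }\lambda\in\C.
\end{equation}

Since $A$ is abelian, $\widetilde\Gamma$ has no free subgroup. Theorem~\ref{thm:pontryagin} gives a $\widetilde\Gamma$-invariant subspace $W\subset\Pi$ of finite codimension on which $h\ge0$. Let $H$ and $L$ be the Zariski closures of the images of $\widetilde\Gamma$ and $A$ in $\GL(\Pi/W)$. Then $L$ is a closed normal subgroup of $H$, so $H/L$ is a linear algebraic group. We obtain a homomorphism $\rho\colon\Gamma\to H/L$.

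The group $A$ preserves the span of the image of $z$ in $\Pi/W$, and hence so does $L$. If $\rho(g)$ were trivial, the image of $T$ would lie in $L$. We would then have $Tz-\lambda z\in W$ for some $\lambda$, contradicting \eqref{eq:negative}.
\end{proof}

\begin{rmk}
The second paragraph of Theorem~\ref{thm:main} also holds for the disc, the annulus and every other compact connected planar surface. One collapses each boundary component to a point. It holds for the projective plane as well, by taking orientation-preserving lifts to the sphere.
\end{rmk}

\begin{cor}\label{cor:simple}
An infinite simple group without free subgroups has no nontrivial action on $S^2$ by area-preserving homeomorphisms. Every such action of Thompson's group $F$ factors through its abelianization $\Z^2$.
\end{cor}

\begin{proof}
An infinite simple group has no nontrivial virtually solvable quotient, so the first assertion follows from Theorem~\ref{thm:main}. The commutator subgroup of $F$ is infinite and simple~\cite{CFP}, and has no free subgroup~\cite{BS}.
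\end{proof}

For amenable groups, no invariant measure needs to be assumed.

\begin{cor}\label{cor:amenable}
Let $\Gamma$ be a finitely generated amenable group acting on $S^2$ by homeomorphisms. Then the intersection of the finite index subgroups of $\Gamma$ fixes every minimal set pointwise. In particular, if $\Gamma$ has no nontrivial finite quotient, it has a global fixed point.
\end{cor}

\begin{proof}
An amenable group has no free subgroup. A minimal set carries an invariant probability measure, whose support is the whole set. By Theorem~\ref{thm:main} and Malcev's theorem, an element moving a point of this set has nontrivial image in a finite quotient of $\Gamma$.
\end{proof}

\subsection{Failure of the classical alternative}

We finish by showing that ``residually virtually solvable'' cannot be replaced by ``virtually solvable'' in Theorem~\ref{thm:main}. Consider the permutations of $\Z^{\N}$ defined recursively, for $k\in\Z$ and $\omega\in\Z^{\N}$, by $a(k,\omega)=(k+1,\omega)$ and
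\begin{align*}
b(k,\omega)&=(k,a\omega),&c(k,\omega)&=(k,a\omega),&d(k,\omega)&=(k,\omega)&&\text{for $k$ even},\\
b(k,\omega)&=(k,c\omega),&c(k,\omega)&=(k,d\omega),&d(k,\omega)&=(k,b\omega)&&\text{for $k$ odd}.
\end{align*}
They generate Grigorchuk's torsion-free group of intermediate growth~\cite{Grigorchuk}; see Navas~\cite{Navas} for this description. Such a group has no free subgroup, and it is not virtually solvable by the Milnor--Wolf theorem.

\begin{thm}\label{thm:growth}
The group $\langle a,b,c,d\rangle$ acts faithfully on $S^2$ by area-preserving homeomorphisms.
\end{thm}

\begin{proof}
Let $G_0$ be the trivial group, and put $G_{n+1}=(G_n\times G_n)\rtimes\Z$, where the generator of $\Z$ exchanges the two factors. The group $G_{n+1}$ acts faithfully on $\Z\times\Z^n$. The generator of $\Z$ translates the first coordinate, and $(u_0,u_1)$ sends $(k,\omega)$ to $(k,u_{k\bmod2}\,\omega)$. By induction, $a,b,c,d$ act on the first $n$ coordinates through $G_n$. Thus $\langle a,b,c,d\rangle$ embeds in $\prod_nG_n$.

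We show by induction that $G_n$ acts faithfully on a round disc by area-preserving homeomorphisms fixing the boundary. Let $\sigma$ rotate each concentric circle of the disc, by the angle $\pi$ on an inner disc, and by an angle decreasing continuously to $0$ on the surrounding annulus. Choose a small round disc $B$ in the inner disc with $\sigma B\cap B=\emptyset$. Let one copy of $G_n$ act on $B$, and let its conjugate by $\sigma$ act on $\sigma B$. The map $\sigma^2$ is the identity on the inner disc, while $\sigma$ has infinite order on the annulus. Hence we obtain a faithful action of $G_{n+1}$.

Finally, transport these actions, by charts which multiply area by a constant, to pairwise disjoint discs in $S^2$ whose diameters tend to $0$. Together they define a faithful action of $\prod_nG_n$ by area-preserving homeomorphisms.
\end{proof}

\end{document}
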